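\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem*{rema}{Remark}

\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\Cat}{\mathrm{Cat}}

\begin{document}

\title{\bf Growth of subtrees and phase transition\\ for the contact process on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given an infinite, locally finite, connected graph, let $t_n$ be the number of its subtrees which have $n$ vertices and contain a fixed root. We prove that the contact process has a sub-critical phase if and only if $\liminf t_n^{1/n}<\infty$, and we bound the critical parameter on both sides by powers of this quantity.

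Ménard and Singh showed that a sub-critical phase exists when cumulative merging with exponent $\alpha\geq 5/2$ produces no infinite cluster, and asked about $\alpha=1$. We deduce that their theorem holds for every $\alpha>1$ and fails for $\alpha=1$. We also obtain a sub-critical phase for summable long-range percolation in any dimension and for the uniform infinite planar quadrangulation.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines the graphs on which a weak enough infection dies out. Let $G=(V,E)$ be an infinite, locally finite, connected simple graph with a root $o$. In the contact process of Harris \cite{Harris}, every vertex is healthy or infected, and:
\begin{itemize}
\item an infected vertex recovers at rate $1$;
\item an infected vertex transmits the infection along each of its edges at rate $\lambda>0$.
\end{itemize}
We write $\lambda_c$ for the infimum of the rates at which the process started from $o$ survives forever with positive probability; see \cite{Li99} for background. Always $\lambda_c<\infty$, and $\lambda_c>0$ when the degrees are bounded. With unbounded degrees, $\lambda_c$ may vanish even if vertices of large degree are very rare \cite{Pem}.

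\medskip

Ménard and Singh \cite{MS} proved that $\lambda_c>0$ on random geometric graphs and on Poisson--Delaunay triangulations. They derived this from a sufficient condition valid on any graph: their \emph{cumulative merging} procedure, run with an exponent $\alpha\geq5/2$, should create no infinite cluster. They left open whether $\alpha=1$ is enough.

Later work on extinction has concerned graphs which are tree-like or one-dimensional. On supercritical Galton--Watson trees, $\lambda_c>0$ exactly when the offspring law has an exponential moment, by Huang and Durrett \cite{HD} and Bhamidi, Nam, Nguyen and Sly \cite{BNNS}. Komjáthy, Seiler and Valesin \cite{KSV} obtained nearly matching conditions for trees of cliques. For long-range percolation on $\Z$ with edge probabilities $|x-y|^{-s}$, Can \cite{Can} proved $\lambda_c>0$ for $s>102$. Jahnel, Lüchtrath and Mönch \cite{JLM1}, and also Gomes, Hilário, de Lima and Mountford \cite{GHLM}, reached $s>2$, and it is conjectured in \cite{JLM1} that summability suffices. In the other direction, it is shown in \cite{JLM2} that $\lambda_c\leq20p_c$ whenever the bond percolation threshold $p_c$ is below $1/2$, and that $\lambda_c$ may vanish while $p_c=1$. We know of no earlier condition which is both necessary and sufficient on general graphs.

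\bigskip

\noindent\textit{Heuristic.} Let each infected vertex remember who infected it, and allow it to recover only when all those it has infected have recovered. This helps the infection. The modified process is a random subtree of $G$ which gains and loses leaves, and it is reversible for the weights $\lambda^{|T|}$. It therefore cannot grow large if there are few subtrees.

Suppose instead that there are $M^n$ subtrees of size $n$ containing $o$, with $M$ huge. Then some connected set of size $n$ has either a very large boundary or very many spanning trees. In both cases, a vertex of the set which recovers is typically reinfected soon by a neighbour. Communication inside the set costs a factor $\lambda^{O(n)}$, which is small compared with this gain. So the infection should stay near $o$ long enough to reach the corresponding set of size $n+1$, and so on.

\bigskip

We turn this into a theorem in Sections \ref{sec:ext} and \ref{sec:surv}. Let $t_n$ be the number of subtrees of $G$ (not necessarily induced) which have $n$ vertices and contain $o$, and set
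\[
\tau(G)=\liminf_{n\to\infty}t_n^{1/n}\in[1,\infty].
\]

\begin{theo}\label{theo:main}
There is a universal constant $\kappa$ such that, for the contact process started from $o$ on any infinite, locally finite, connected simple graph $G$:
\begin{enumerate}
\item If $\lambda\,\tau(G)<1$, the process dies out almost surely.
\item If $\lambda\leq1/2$ and $\lambda^{\kappa}\tau(G)>1$, then with positive probability $o$ is infected at arbitrarily large times.
\end{enumerate}
In particular, $\lambda_c>0$ if and only if $\tau(G)<\infty$.
\end{theo}

It follows that the thresholds for global and local survival always vanish together. We do not obtain the best value of $\kappa$; see Section \ref{sec:questions}.

In Section \ref{sec:CMP} we return to cumulative merging. Let $\ell:[0,\infty)\to[0,\infty)$ be non-decreasing and unbounded, with $\ell(0)=0<\ell(1)$. Given $\Delta\geq0$, put $r(A)=\sum_{x\in A}\deg(x)\ind_{\{\deg(x)\geq\Delta\}}$. Following \cite{MS}, call a partition of $V$ \emph{admissible} if any two distinct classes satisfy
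\[
d(C,C')>\ell\big(\min\{r(C),r(C')\}\big),
\]
where $d$ is the graph distance. Cumulative merging produces the finest admissible partition, so it has no infinite cluster exactly when some admissible partition has only finite classes. Theorem 4.1 of \cite{MS} says that this implies $\lambda_c>0$ when $\ell(u)=u^\alpha$ with $\alpha\geq5/2$. We find all the functions $\ell$ for which the implication is true.

\begin{theo}\label{theo:CMP}
Let $S=\sum_{k\geq0}2^k/\ell(2^k)$.
\begin{enumerate}
\item If $S<\infty$ and $G$ has an admissible partition into finite classes, then $\lambda_c\geq\dfrac1{e(\Delta+8S)}$.
\item If $S=\infty$, there is a tree with $\lambda_c=0$ whose partition into singletons is admissible for $\Delta=3$.
\end{enumerate}
In particular, Theorem 4.1 of \cite{MS} holds for every $\alpha>1$ and is false for $\alpha=1$.
\end{theo}

On a random graph, it is enough to bound the expectation of $t_n$. This is done in Section \ref{sec:random}.

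\begin{theo}\label{theo:random}\
\begin{enumerate}
\item Consider either a graph on a countable set whose edges are independent and whose expected degrees are at most $v$, or the graph on a unit Poisson process in $\R^d$ in which $x$ and $y$ are joined independently with probability $g(x-y)$, where $g$ is even and $\int g=v$. If $0<v<\infty$, then almost surely $\lambda_c\geq1/(ev)$ on every infinite component.
\item On the uniform infinite planar quadrangulation, $\lambda_c\geq1/18$ almost surely.
\end{enumerate}
\end{theo}

The first item proves the conjecture of \cite{JLM1}, in every dimension. It also gives an explicit bound for the random geometric graphs of \cite{MS}. The second item concerns a family of graphs proposed for study in \cite[Section 3.3]{MS}. Some open questions are collected in Section \ref{sec:questions}.

\section{Extinction and reversible growth of trees}\label{sec:ext}

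\subsection{Comparison with a process of subtrees}

We use the graphical construction. Each vertex carries a Poisson process of \emph{recovery marks} of rate $1$, and each oriented edge a Poisson process of \emph{arrows} of rate $\lambda$. A vertex is infected at time $t$ if it is reached from the initial configuration by a path which moves forward in time, uses finitely many arrows and meets no mark. We write $B_n$ for the ball of radius $n$ around $o$, and $\partial A$ for the set of vertices outside $A$ with a neighbour in $A$.

Item 1 of Theorem \ref{theo:main} follows from the next bound, applied along a subsequence realising the lower limit.

\begin{prop}\label{prop:ext}
For every $n\geq2$, the contact process started from $o$ survives with probability at most $n\,t_n\,\lambda^{n-1}$.
\end{prop}

\begin{proof}
We build a process $T_t$ whose values are $\emptyset$ or subtrees containing $o$. It starts from $\{o\}$ and is stopped when it becomes empty or has $n$ vertices. An arrow from $x\in T_t$ to $y\notin T_t$ adds $y$ to the tree as a child of $x$. A mark at $x\in T_t$ removes $x$ if $x$ has no child, and is ignored otherwise.

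Every infected vertex belongs to $T_t$ until the process is stopped. Indeed, an arrow leaving an infected vertex ends in the tree once it has been processed, and a vertex which leaves the tree has just recovered. The state space is finite, so on survival $T_t$ reaches size $n$ before $\emptyset$.

Form a network on the state space. Join $T$ to each tree obtained from it by adding one leaf, with conductance $\lambda^{|T|}$, and join $\emptyset$ to $\{o\}$ with conductance $1$. The jump rates from $T$ are these conductances divided by $\lambda^{|T|-1}$, so the jump chain is the random walk on the network. The only edge at $\emptyset$ leads to $\{o\}$ and has conductance $1$. Hence the probability of reaching size $n$ before $\emptyset$ equals the effective conductance between $\emptyset$ and the trees of size $n$ \cite[Chapter 2]{LP}. This is at most the total conductance of the edges at those trees, which is at most $nt_n\lambda^{n-1}$.
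\end{proof}

\begin{rema}
When $G$ is a regular tree, $T_t$ is essentially the reversible system studied by Puha \cite{Puha}. Keeping ancestors infected is also the device used in \cite{BNNS} and \cite{KSV}. The point here is that reversibility persists on graphs with cycles, provided the state records the genealogy. The proof allows multiple edges, each with its own arrows.
\end{rema}

\subsection{Counting subtrees}

We shall use the following standard estimate twice.

\begin{lemm}\label{lem:count}
Let $K\geq1$ and let $\mathcal A_n$ be the family of connected sets of $n$ vertices containing $o$.
\begin{enumerate}
\item If $\sum_{x\in A}\deg(x)\leq Kn$ for all $A\in\mathcal A_n$, then $t_n\leq(eK)^n$.
\item If $|A\cup\partial A|\leq Kn$ for all $A\in\mathcal A_n$, then $|\mathcal A_n|\leq(eK)^n$.
\end{enumerate}
\end{lemm}

\begin{proof}
Discover a subtree from $o$ by asking, in a fixed order, whether the edges touching the part already discovered belong to it. The answers determine the subtree. There are at most $Kn$ of them, and exactly $n-1$ are positive. So $t_n\leq\binom{\lfloor Kn\rfloor}{n-1}\leq(eK)^n$. For item 2, ask about vertices instead of edges.
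\end{proof}

\section{Survival on graphs with many subtrees}\label{sec:surv}

This section proves item 2 of Theorem \ref{theo:main}. Throughout, $\lambda\leq1/2$, and $c,C$ are positive universal constants which may change from line to line.

We first bound the extinction probability of a one-dimensional chain with arbitrary recovery probabilities (Section \ref{sec:1D}). We then use the abundance of subtrees to find a connected set whose vertices are often reinfected by their neighbours, and we make these reinfections independent (Section \ref{sec:bridges}). This allows us to run the chain along a tour of the set (Section \ref{sec:coupling}). The scales are linked in Section \ref{sec:end}.

\subsection{A one-dimensional chain}\label{sec:1D}

Fix $N\geq2$, $p\in(0,1/2]$ and $\delta_1,\dots,\delta_N\in(0,1-p]$. Let $(\zeta_t)$ be the Markov chain on subsets of $\{1,\dots,N\}$ in which each step has two phases.
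\begin{itemize}
\item \emph{Recovery.} Each occupied site $i$ is emptied with probability $\delta_i$.
\item \emph{Infection.} Each remaining site occupies each of its neighbours with probability $p$.
\end{itemize}
All choices are independent.

\begin{prop}\label{prop:1D}
If $\zeta_0=\{1\}$, then $\P\{N\in\zeta_N\}\geq p^{2N}$ and, for every integer $T\geq N$,
\[
\P\{N\in\zeta_N,\ \zeta_T=\emptyset\}\leq e\,(T+2)\,(8p^{-5})^N\prod_{i=1}^N\delta_i .
\]
\end{prop}

Only the product of the $\delta_i$ matters, however they are arranged. Product criteria of this kind for survival on $\Z$ are due to Liggett \cite{Li92}, and the recursion below is modelled on that of Holley and Liggett \cite{HL}. We derive it from an inequality of van den Berg, Häggström and Kahn.

\begin{theo}[{\cite[Theorem 4]{BHK}}]\label{theo:BHK}
Consider independent bond percolation, with arbitrary edge probabilities, on a finite planar directed graph. Suppose that the vertices of a face-bounding cycle (orientations being ignored) are, in cyclic order, $u_1,\dots,u_k,a_1,\dots,a_m,w,b_1,\dots,b_l$, and let $U\subset\{u_1,\dots,u_k\}$. Conditionally on $\{U\to w\}$, the variables $\ind_{\{U\to a_i\}}$ and $\ind_{\{U\not\to b_j\}}$ are positively associated.
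\end{theo}

\begin{proof}[Proof of Proposition \ref{prop:1D}]
The first bound is obtained by moving one site to the right at each step.

\medskip\noindent\textbf{Step 1. Planarity.}
Represent a step by three layers of directed edges. The first has vertical edges, open with probabilities $1-\delta_i$. The second has open vertical edges, and diagonals $i\to i+1$ open with probability $p$. The third is the same with diagonals $i\to i-1$. A move to the right followed by a move to the left returns to a site already occupied, so this planar percolation generates the chain.

In each layer, the difference between the positions of two paths changes by at most one. Hence a path from site $1$ at time $0$ to site $N$ at time $N$ meets every path from time $0$ to time $T$. Writing $\bar\zeta$ for the chain started from $\{1,\dots,N\}$, we get
\begin{equation}\label{eq:full}
\P\{N\in\zeta_N,\ \zeta_T=\emptyset\}\leq\P\{\bar\zeta_T=\emptyset\}.
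\end{equation}

\medskip\noindent\textbf{Step 2. A stationary version.}
Add a site $N+1$ which is never occupied, and a site $0$ which is resampled before each infection phase and is occupied with probability $\beta=1/(T+2)$. When occupied, site $0$ infects site $1$ with probability $p$. Let $\eta$ be the stationary configuration just before an infection phase, and put $\sigma_k=\P\{k\in\eta\}$. By stationarity, $\sigma_k\geq p^2\sigma_{k-1}$ for $1\leq k\leq N$. For $0\leq l<r\leq N+1$, let $(l,r)$ denote the set of sites strictly between $l$ and $r$, and define
\[
X(l,r)=\P\big\{\eta\cap(l,r)=\emptyset,\ \eta\cap\{l,r\}\neq\emptyset\big\}.
\]
Site $0$ stays empty during $T+1$ consecutive infection phases with probability $(1-\beta)^{T+1}\geq1/e$. Therefore
\begin{equation}\label{eq:source}
X(0,N+1)=\beta\,\P\{\eta\cap(0,N+1)=\emptyset\}\geq\frac{\P\{\bar\zeta_T=\emptyset\}}{e(T+2)}.
\end{equation}

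We claim that, for $l<k<r$,
\begin{equation}\label{eq:neg}
\P\{\eta\cap(l,r)=\{k\}\}\leq\frac{X(l,k)X(k,r)}{\sigma_k}.
\end{equation}
To see this, start the chain from the empty set at a finite time in the past. Apply Theorem \ref{theo:BHK} with $U$ the column of site $0$, whose edges towards column $1$ are open with probability $\beta p$, and with $w$ the site $k$ in the top row. Edges of probability zero can be added to make the outer boundary a cycle. Given that $k$ is occupied, the events that $(l,k)$ is empty and that $(k,r)$ is empty are then negatively correlated. Sending the starting time to $-\infty$ gives \eqref{eq:neg}.

\medskip\noindent\textbf{Step 3. The recursion.}
Let $r-l\geq2$. In one step, the interval $(l,r)$ goes from empty to non-empty with probability at least $p^2X(l,r)$. By stationarity, the opposite transition has the same probability. That transition requires some $k\in(l,r)$ to be emptied in the recovery phase, and all the other sites of $(l,r)$ to be empty after this phase. Changing the outcome of the recovery at $k$ shows that its probability is at most
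\[
\sum_{l<k<r}\frac{\delta_k}{1-\delta_k}\,\P\{\eta\cap(l,r)=\{k\}\}.
\]
With \eqref{eq:neg}, this yields
\[
X(l,r)\leq\sum_{l<k<r}\frac{\delta_k}{p^3\sigma_k}\,X(l,k)X(k,r).
\]
By induction, $\Cat_j$ denoting the $j$-th Catalan number,
\[
X(l,r)\leq\Cat_{r-l-1}\prod_{l<k<r}\frac{\delta_k}{p^3\sigma_k}\ \prod_{l<k\leq r}X(k-1,k).
\]
Now $X(k-1,k)\leq\sigma_{k-1}+\sigma_k\leq2p^{-2}\sigma_k$ for $k\leq N$, and $X(N,N+1)\leq1$. The densities cancel, and $X(0,N+1)\leq(8p^{-5})^N\prod_k\delta_k$. We conclude with \eqref{eq:full} and \eqref{eq:source}.
\end{proof}

\subsection{Bridges over recovery marks}\label{sec:bridges}

A vertex $y$ protects a neighbour $x$ by catching the infection from $x$ and returning it a little later. In the next lemma, $H_y$ is the set of vertices protected by $y$, the time scale of the protection of $x$ is $1/m_x$, and $w_x$ measures its strength. The universal constants $c_0,c_1\in(0,1)$ are fixed in Lemma \ref{lem:bridges} and in \eqref{eq:c1}; the lemma holds for any choice of them.

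\begin{lemm}\label{lem:choice}
For every $L>0$ there is $\kappa$, depending only on $L$, with the following property. If $n\geq2$ and $t_n\geq\lambda^{-\kappa n}$, then there exist $A\in\mathcal A_n$, even integers $m_x\geq2$ for $x\in A$, and for each $y\in V$ a set $H_y\subset A$ of neighbours of $y$ and a number $q_y$, such that every $y$ with $H_y\neq\emptyset$ is of one of two types:
\begin{itemize}
\item[(a)] $H_y=\{x\}$, $m_x=2$ and $q_y=c_0\lambda^2$;
\item[(b)] $m_x$ takes the same value $m\geq256/\lambda$ for all $x\in H_y$, $|H_y|\geq m^6$ and $q_y=\dfrac{\log m}{8|H_y|}$.
\end{itemize}
Moreover, setting $w_x=\sum_{y:\,x\in H_y}q_y$, we have
\begin{equation}\label{eq:gain}
\prod_{x\in A}4m_xe^{-c_1w_x}\leq\lambda^{Ln}.
\end{equation}
\end{lemm}

\begin{proof}
Put $K=\lambda^{-\kappa/2}/e$. Suppose first that some $A\in\mathcal A_n$ has $|A\cup\partial A|>Kn$. Take $m_x=2$ for all $x$, and let each $y\in\partial A$ be of type (a), protecting one of its neighbours in $A$. The product is at most $8^n\exp(-c_0c_1\lambda^2(K-1)n)$, which gives \eqref{eq:gain} for $\kappa$ large.

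Otherwise, by Lemma \ref{lem:count}, some $A\in\mathcal A_n$ has at least $\lambda^{-\kappa n/2}$ spanning trees. Let $k_y$ be the number of neighbours of $y$ in $A$. A spanning tree is determined by the parent of each vertex, so
\[
\sum_{y\in A}\log k_y\geq\frac{\kappa n}{2}\log\frac1\lambda .
\]
Let $\mathcal M=\{2^{2^j}:j\geq1\}$. Choose the $m_x$ independently, equal to $m\in\mathcal M$ with probability $1/m$ and to $2$ with the remaining probability. Then $\E[\log(4m_x)]\leq C$.

For $y\in A$ with $k_y\geq(256/\lambda)^{16}$, let $m$ be the largest element of $\mathcal M$ such that $m^8\leq k_y$. Then $m>k_y^{1/16}\geq256/\lambda$. The number of neighbours $x\in A$ of $y$ with $m_x=m$ is binomial with mean at least $m^7$. By Chebyshev's inequality, it is at least $m^6$ with probability at least $1/2$. When this happens, let $H_y$ be the set of these neighbours and let $y$ be of type (b). It then contributes $\frac18\log m\geq\frac1{128}\log k_y$ to $\sum_xw_x$. In all other cases, set $H_y=\emptyset$. We obtain
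\[
\E\sum_{x\in A}\big(c_1w_x-\log(4m_x)\big)\geq\frac{c_1n}{256}\Big(\frac\kappa2\log\frac1\lambda-16\log\frac{256}\lambda\Big)-Cn .
\]
For $\kappa$ large this exceeds $Ln\log(1/\lambda)$, so some outcome satisfies \eqref{eq:gain}.
\end{proof}

Fix such a structure, and extend the graphical construction to negative times. We call \emph{windows} the intervals $[t,t+1)$ with $t\in\Z$, and \emph{slots of $x$} the intervals $[j/m_x,(j+1)/m_x)$ with $j\in\Z$. Split the arrows of each oriented edge into ten independent Poisson processes of rate $\lambda'=\lambda/10$. The arrows of the first two are called \emph{departures} and \emph{returns}.

Let $x\in H_y$. A \emph{bridge of $x$ through $y$}, over two consecutive slots of $x$, consists of a departure $x\to y$ in the first slot and a return $y\to x$ in the second, where $y$ has no mark in either slot. If $x$ is infected at the departure time, it is infected at the return time.

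All bridges through $y$ depend on the marks of $y$, and $y$ may itself belong to $A$. The next lemma removes these dependencies.

\begin{lemm}\label{lem:bridges}
There are universal constants $\theta,c_0\in(0,1)$ such that the graphical construction can be enlarged to carry the following mutually independent variables.
\begin{enumerate}
\item For each vertex and each window, five geometric variables $\Gamma$ with $\P\{\Gamma\geq k\}=\theta^k$. Each of them is at least the number of marks of the vertex in the window.
\item For each $y$, each $x\in H_y$ and each pair of consecutive slots of $x$, a Bernoulli variable of parameter $q_y$. When it equals $1$, a bridge of $x$ through $y$ over these slots exists, and one is \emph{selected}.
\end{enumerate}
Let $\kF$ be generated by these variables and the marks. Given $\kF$, the departure and return times of the selected bridges are independent and uniform in their slots, and the other eight families of arrows are Poisson processes, independent of these times and of each other. Finally, for integer $t$, everything attached to windows and pairs of slots before time $t$ is independent of the marks and arrows after time $t$.
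\end{lemm}

\begin{proof}
The ratio $\P\{\Poi(1)\geq k\}/\P\{\Poi(2)\geq k\}$ is less than $1$ for $k\geq1$, and is at most $e2^{-k}$. So it is at most $\theta^{5k}$ for some $\theta<1$ and all $k\geq0$. For each vertex and each window, sample independently a Poisson process $R'$ of rate $2$ and five geometric variables. The minimum of $|R'|$ and of these five variables stochastically dominates $\Poi(1)$. We may therefore choose a $\Poi(1)$ number not exceeding this minimum, and take as recovery marks a uniformly chosen subset of $R'$ of that size. This gives item 1.

The Bernoulli variables will be built from $R'$, the numbers of departures and returns in each slot, and extra randomness. They are thus independent of the geometric variables. Fix $y$ with $H_y\neq\emptyset$, and let $m$ be the common value of $m_x$ on $H_y$. A slot contains a point of the process $R'$ of $y$ with probability $\varepsilon=1-e^{-2/m}$. Write the indicator of this event as a product of two independent Bernoulli variables of parameter $\sqrt\varepsilon$. Assign one factor to each of the two pairs of consecutive slots containing this slot. Call a pair \emph{free} if both factors assigned to it vanish. Pairs are free independently, with probability $f=(1-\sqrt\varepsilon)^2$, and $y$ has no mark in a free pair.

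For a given pair, each $x\in H_y$ independently has a departure in the first slot and a return in the second, with probability $a=(1-e^{-\lambda'/m})^2$. Let $Z$ be the set of such $x$ if the pair is free, and $Z=\emptyset$ otherwise. The sets $Z$ are independent for different $y$ and different pairs. It remains to find inside $Z$ a set which contains each element of $H_y$ independently with probability $q_y$.

For type (a), this is possible because $fa\geq c_0\lambda^2$ for a suitable $c_0$. For type (b), put $k=|H_y|$. We have $a\geq m^{-4}\geq q_y$ and $1-f\leq3/\sqrt m$. Since $m\geq256$,
\[
\P\{Z=\emptyset\}\leq\frac3{\sqrt m}+e^{-m^2}\leq m^{-1/4}=e^{-2kq_y}\leq(1-q_y)^k .
\]
Conditioned on being positive, $|Z|$ has the law of $\Bin(k,a)$ conditioned on being positive. By monotonicity of the likelihood ratio, this dominates $\Bin(k,q_y)$ conditioned in the same way. Hence $|Z|$ dominates $\Bin(k,q_y)$. As $Z$ is exchangeable, a uniform subset of $Z$ whose size is the coupled binomial variable has the required law.

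To select a bridge, choose one departure and one return uniformly among those of the two slots. So far we have used only the numbers of these arrows, so their times are uniform given $\kF$. The last assertion is clear from the construction.
\end{proof}

We also need to know that a vertex which receives many infections is infected most of the time. For a set of times, $|\cdot|$ denotes Lebesgue measure.

\begin{lemm}\label{lem:feed}
Let $I$ be a set of times contained in a window where a vertex has at most $k$ marks, at fixed positions. Suppose that the vertex receives infections at the points of a Poisson process of intensity at least $\mu$ on $I$. Let $I'$ be the set of times of $I$ which follow one of these points with no mark in between. Then
\[
\P\{|I\setminus I'|>h\}\leq\P\{\Poi(\mu h)\leq k\}.
\]
If $k$ is replaced by a variable $\Gamma$ of Lemma \ref{lem:bridges}, the right-hand side has mean $e^{-(1-\theta)\mu h}$.
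\end{lemm}

\begin{proof}
We may assume that the intensity equals $\mu$. Run a clock during $I\setminus I'$. The infections received while it runs form a Poisson process of rate $\mu$ for this clock. Each of them stops the clock at least until the next mark, so the $(k+1)$-th stops it for good. The mean of the bound is $\E[\theta^{\Poi(\mu h)}]$.
\end{proof}

\subsection{Running the chain along a tour}\label{sec:coupling}

Set
\begin{equation}\label{eq:c1}
c_1=1-e^{-(1-\theta)/8}.
\end{equation}
Keep the structure given by Lemma \ref{lem:choice}. It lies inside $B_n$. Let $\xi$ be the contact process restricted to $B_n$ and started from $o$.

\begin{prop}\label{prop:coupling}
One can construct together with $\xi$ the chain $\zeta$ of Section \ref{sec:1D}, started from $\{1\}$, with parameters
\[
N=2n,\qquad p\geq c\lambda^2,\qquad\prod_i\delta_i\leq\lambda^{Ln},
\]
in such a way that $\zeta_{t+1}\neq\emptyset$ implies $\xi_t\neq\emptyset$, and that $(\zeta_N,\xi_N)$ is independent of the marks and arrows after time $N$.
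\end{prop}

\begin{proof}
Explore a spanning tree of $A$ depth-first from $o$, writing down each vertex when it is first entered and when it is finally left. This gives a list $x_1=o,\dots,x_N$ in which every vertex of $A$ appears twice. Consecutive entries are equal, adjacent or siblings. So for each ordered pair $(i',i)$ of neighbouring sites we can choose a \emph{relay} $u\in A$ at distance at most $1$ from both $x_{i'}$ and $x_i$.

To avoid special cases, give every vertex fictitious arrows to itself. Reserve for the pair $(i',i)$ one process of arrows $x_{i'}\to u$ and one process of arrows $u\to x_i$. An oriented edge is needed at most four times in each of these two roles, so the eight remaining families suffice. In each window, we use the five geometric variables of a vertex as follows: one for its role as a relay, and, for each of its two sites, one for recovery and one for infection.

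Call the site $i$ \emph{heavy} if it is the second occurrence of a vertex $x$ with $2m_xe^{-c_1w_x}\leq1/2$, and set $\delta_i=2m_xe^{-c_1w_x}$. Call the other sites \emph{light}, and set $\delta_i=\theta$ for them. By \eqref{eq:gain}, $\prod_i\delta_i\leq\lambda^{Ln}$.

We construct $\zeta$ so that, at each integer time $t$:
\begin{itemize}
\item if $i\in\zeta_t$ is light, then $x_i$ is infected at time $t$;
\item if $i\in\zeta_t$ is heavy, we know a set of times at which $x_i$ is infected, which fills at least half of the last slot of $x_i$ before $t$, and the departure times of the bridges of $x_i$ leaving this slot have not been revealed.
\end{itemize}
This holds at $t=0$, since site $1$ is light. It clearly gives the required implication.

The step from $t$ to $t+1$ is a sequence of \emph{tests}. Given $\kF$ and all that has been revealed, a test will succeed with probability at least some number $\psi$. This number depends only on the results of earlier tests and on a group of variables from Lemma \ref{lem:bridges} which is used by no other test. Using extra randomness, we discard some successes so that the conditional probability is exactly $\psi$. The groups are independent. Therefore, given only the results of the earlier tests, the test succeeds with probability equal to the mean of $\psi$ over its group. By discarding more successes, we may replace this mean by any smaller number.

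\medskip\noindent\textbf{Step 1. Recovery.}
A light site $i\in\zeta_t$ is kept if its recovery variable $\Gamma$ vanishes, which has probability $1-\delta_i$. Then $x_i$ is infected throughout the window.

Let $i\in\zeta_t$ be heavy, and write $x=x_i$ and $m=m_x$. Number the slots of the window from $1$ to $m$, and let $I_0$ be the known set in the preceding slot. For $j=1,\dots,m$, reveal the times of the selected bridges of $x$ from slot $j-1$ to slot $j$, and let $b_j$ be their number. Those which depart during $I_{j-1}$ infect $x$ when they return. Let $I_j$ be the set of times of slot $j$ which follow such a return with no mark of $x$ in between. The site is kept if $|I_j|\geq1/(2m)$ for all $j$, and $I_m$ is then its new known set.

Condition on $\kF$ and on $I_{j-1}$, with $|I_{j-1}|\geq1/(2m)$. The $b_j$ bridges are independent and uniform. They can be coupled with a Poisson process of bridges of total mean $b_j/2$, which they contain except with probability
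\[
\P\{\Poi(b_j/2)>b_j\}\leq2^{-b_j}e^{b_j/2}\leq e^{-b_j/6}.
\]
For this Poisson process, the returns of the bridges departing in $I_{j-1}$ have intensity at least $mb_j/4$. By Lemma \ref{lem:feed} with $h=1/(2m)$, the test fails at slot $j$ with probability at most
\[
e^{-b_j/6}+\P\{\Poi(b_j/8)\leq\Gamma\mid b_j,\Gamma\},
\]
where $\Gamma$ is the recovery variable of $i$. Now $b_j$ is a sum of independent Bernoulli variables, has mean $w_x$, and is independent of $\Gamma$. So this bound has mean at most $2\E[e^{-(1-\theta)b_j/8}]\leq2e^{-c_1w_x}$. Summing over $j$, we see that the site can be kept with probability exactly $1-\delta_i$.

In both cases, since $m$ is even, the vertex of a kept site is known to be infected during a subset of $[t,t+1/2]$ of measure at least $1/4$.

\medskip\noindent\textbf{Step 2. Relays.}
Each site $i$ which is not kept but has a kept neighbour chooses one such neighbour $i'$, and makes an \emph{attempt} through the relay of $(i',i)$. Suppose that $j\geq1$ attempts go through the vertex $u$. Let $I$ be the set of times in $[t,t+1/2]$ at which, for at least $j/4$ of these attempts, the source $x_{i'}$ is known to be infected. Then $j/4\leq j|I|+j/8$, so $|I|\geq1/8$.

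On $I$, the reserved arrows infect $u$ with intensity at least $\lambda'j/4$. Reveal them, and call $u$ \emph{ready} if the set $I'$ of Lemma \ref{lem:feed} has measure at least $1/16$. Apply that lemma with $h=1/16$ and the relay variable of $u$. We can make $u$ ready with probability exactly
\[
1-(1-p_1)^j,\qquad\text{where }p_1=1-e^{-(1-\theta)\lambda'/64}.
\]
This is the probability that at least one of $j$ independent trials of parameter $p_1$ succeeds. Using extra randomness, we may thus \emph{accept} the attempts independently with probability $p_1$, in such a way that the relay of every accepted attempt is ready.

\medskip\noindent\textbf{Step 3. Infection.}
An accepted attempt of $i$ succeeds if one of its reserved arrows $u\to x_i$ occurs during $I'$ and the infection variable $\Gamma$ of $i$ vanishes. Then $x_i$ is infected throughout $[t+1/2,t+1]$, an interval which contains its last slot. Hence $i$ may be put in $\zeta_{t+1}$, whether it is light or heavy. Altogether, attempts succeed independently with probability
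\[
2p:=p_1\,(1-e^{-\lambda'/16})\,(1-\theta)\geq c\lambda^2 .
\]
In the infection phase of the chain, empty sites with an occupied neighbour become occupied independently, each with probability at most $2p$. After discarding some successes we therefore obtain exactly the transition of the chain. Note also that $p\leq\min(1/2,1-\theta)$, so $\delta_i\leq1-p$ for all $i$.

The first $N$ steps involve only variables attached to times before $N$, which gives the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}\label{sec:end}

Item 1 was proved in Section \ref{sec:ext}. For item 2, let $b$ be a universal constant to be chosen, and put $T_n=\lceil\lambda^{-bn}\rceil$. Call a subset of $B_n$ \emph{$n$-good} if the contact process restricted to $B_n$ and started from it is still alive at time $T_n$ with probability at least $1-2^{-n}$.

Suppose that $n\geq2$ and $t_n\geq\lambda^{-\kappa n}$. By the Markov property and Propositions \ref{prop:coupling} and \ref{prop:1D}, with $N=2n$,
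\begin{align*}
2^{-n}\,\P\{N\in\zeta_N,\ \xi_N\text{ is not $n$-good}\}
&\leq\P\{N\in\zeta_N,\ \zeta_{N+T_n+1}=\emptyset\}\\
&\leq e\,(2n+T_n+3)\,(8p^{-5})^{2n}\lambda^{Ln}.
\end{align*}
Since $p\geq\lambda^C$, we can choose $L$, and then $\kappa$, depending only on $b$, so that the last expression is at most $2^{-n}p^{4n}/2$. As $\P\{N\in\zeta_N\}\geq p^{4n}$, we get
\begin{equation}\label{eq:good}
\P\{\xi_{2n}\text{ is $n$-good}\}\geq p^{4n}/2\geq\lambda^{Cn},
\end{equation}
where $C$ does not depend on $b$.

Assume now that $\lambda^\kappa\tau(G)>1$, so that \eqref{eq:good} holds for all large $n$. Start from an $n$-good configuration and cut $[0,T_n]$ into periods of length $3n+2$. Suppose that $B_n$ contains an infected vertex at the beginning of a period. With conditional probability at least $(c\lambda)^n$, the infection follows a geodesic and $o$ is infected $n$ units of time later. Given this, by \eqref{eq:good}, the configuration in $B_{n+1}$ at the end of the period is $(n+1)$-good with probability at least $\lambda^{C(n+1)}$. Call the period successful if both events occur. Its conditional probability of success is at least $\lambda^{an}$, for a universal constant $a$ which does not depend on $b$.

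Choose $b=a+4$. For $n$ large, the probability that no period is successful is at most
\[
2^{-n}+\exp\Big(-\Big\lfloor\frac{T_n}{3n+2}\Big\rfloor\lambda^{an}\Big)\leq2^{1-n}.
\]
At the end of the first successful period, we start again with $n+1$ in place of $n$. By \eqref{eq:good}, the process started from $o$ reaches an $n_0$-good configuration with positive probability, for $n_0$ large. Since $\prod_{n\geq n_0}(1-2^{1-n})>0$, with positive probability all the later stages succeed. Each stage lasts at least one unit of time and includes an infection of $o$. This completes the proof. \qed

\section{Connection with cumulative merging}\label{sec:CMP}

\begin{proof}[Proof of Theorem \ref{theo:CMP}, item 1]
We first show that, for infinitely many $n$,
\begin{equation}\label{eq:scale}
\text{every class $C$ meeting $B_n$ satisfies }\ell(r(C))<2n+2 .
\end{equation}
Otherwise, for all large $n$, some class $C_n$ meets $B_n$ and has $\ell(r(C_n))\geq2n+2$. As $d(C_n,C_{n+1})\leq2n+1$, admissibility forces $C_n=C_{n+1}$. This class would have infinite weight, although it is finite.

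Let $n$ satisfy \eqref{eq:scale} and let $A\in\mathcal A_n$. Let $j_k$ be the number of classes which meet $A$ and have weight in $[2^k,2^{k+1})$. These classes are at mutual distance greater than $\ell(2^k)$, and a closed walk of length $2n-2$ visits all of $A$. So $j_k\ell(2^k)\leq2n$ if $j_k\geq2$. If $j_k=1$, then $\ell(2^k)<2n+2$ by \eqref{eq:scale}. In all cases $j_k\leq4n/\ell(2^k)$. Non-zero weights are at least $1$, hence
\[
\sum_{x\in A}\deg(x)\leq\Delta n+\sum_{k\geq0}2^{k+1}j_k\leq(\Delta+8S)\,n .
\]
By Lemma \ref{lem:count}, $\tau(G)\leq e(\Delta+8S)$, and Theorem \ref{theo:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:CMP}, item 2]
For $j\geq0$, let $d_j$ be the largest number $2^k$, $k\geq0$, such that $\ell(2^k)<2^j$, with $d_j=0$ if there is none. Let $2^{j(x)}$ be the largest power of two dividing $x$. Take the half-line $\{1,2,\dots\}$, rooted at $1$, and attach $(d_{j(x)}-2)_+$ leaves to each $x$.

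With $\Delta=3$, leaves have weight zero and each $x$ has weight at most $d_{j(x)}$. If $x\neq y$ have non-zero weights and $j(x)\leq j(y)$, then
\[
d(x,y)\geq2^{j(x)}>\ell(d_{j(x)})\geq\ell\big(\min\{r(x),r(y)\}\big).
\]
Since $\ell(0)=0$, the partition into singletons is admissible. On the other hand,
\[
\sum_{j\geq0}2^{-j}d_j\geq\frac12\sum_{k\geq0}2^k\sum_{j\geq0}2^{-j}\ind_{\{\ell(2^k)<2^j\}}\geq\frac12\sum_{k\geq0}\frac{2^k}{\max\{\ell(2^k),1\}}=\infty .
\]
The integers with $j(x)=j$ have density $2^{-j-1}$. So the number $D_k$ of leaves attached to $\{1,\dots,k\}$ satisfies $D_k/k\to\infty$. Taking $k=\lceil n/2\rceil$, we find $t_n\geq\binom{D_k}{n-k}\geq(D_k/k)^{n-k}$ for $n$ large. Thus $\tau=\infty$, and $\lambda_c=0$ by Theorem \ref{theo:main}.
\end{proof}

\begin{rema}
It is also asked in \cite[Section 5]{MS} whether $\lambda_c=0$ as soon as cumulative merging with $\alpha=1$ has an infinite cluster for every $\Delta$. This fails too. Attach $2^k$ leaves to the vertex $2^k$ of the half-line, for each $k$. Whatever $\Delta$, all but finitely many of these vertices merge. Yet the degrees in any $A\in\mathcal A_n$ sum to at most $4n$, so $\lambda_c\geq1/(4e)$.
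\end{rema}

\section{Phase transitions on random graphs}\label{sec:random}

We prove Theorem \ref{theo:random}. By Fatou's lemma, a bound $\E[t_n]=O(M^n)$ implies $\tau\leq M$ almost surely, hence $\lambda_c\geq1/M$.

\subsection{Graphs with independent edges}

Fix a root; in the Poisson case, add it at the origin. A subtree with $n$ vertices containing the root can be labelled by $\{1,\dots,n\}$ in $(n-1)!$ ways so that the root has label $1$. There are $n^{n-2}$ trees on $\{1,\dots,n\}$. For each of them, the expected number of embeddings sending $1$ to the root is at most $v^{n-1}$. This follows by summing over the position of one leaf at a time, after applying the Mecke formula in the Poisson case. Therefore
\[
\E[t_n]\leq\frac{n^{n-2}v^{n-1}}{(n-1)!}\leq e^nv^{n-1}.
\]
So $\lambda_c\geq1/(ev)$ on the component of the root whenever it is infinite. The statement for all components follows by countability, or by the Mecke formula. \qed

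\subsection{The uniform infinite planar quadrangulation}

This graph is the local limit, as $f\to\infty$, of a uniform rooted planar quadrangulation with $f$ faces \cite{Krikun}. It has multiple edges, which Proposition \ref{prop:ext} allows. By \cite{BG}, the number of quadrangulations with $f$ inner faces and a simple boundary of length $2k$, rooted on the boundary, is
\[
Q(f,k)=3^{f-k}\,\frac{(3k)!}{k!\,(2k-1)!}\;\frac{(2f+k-1)!}{(f-k+1)!\,(f+2k)!}\qquad(f\geq k-1),
\]
and $Q(f,1)$ is the number of rooted quadrangulations with $f$ faces.

Take a quadrangulation together with a subtree of $k$ edges containing the root edge, and cut it open along the subtree. This gives a rooted plane tree and a quadrangulation with a simple boundary of length $2k$, and this pair determines the original one \cite{FS}. The expected number of such subtrees is therefore at most $\Cat_k\,Q(f,k)/Q(f,1)$. As $f\to\infty$, this converges to
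\[
\Cat_k\,\Big(\frac23\Big)^{k-1}\frac{(3k)!}{6\,k!\,(2k-1)!}\leq18^k .
\]
Let $o$ be the origin of the root edge. Every subtree with $k\geq1$ edges which contains $o$ contains an edge leaving $o$, and the root edge is uniform among the edges leaving $o$. Passing to the local limit, we get $\E[t_{k+1}/\deg(o)]\leq18^k$. By Fatou's lemma, $\tau\leq18$ almost surely. \qed

\section{Questions and possible improvements}\label{sec:questions}

Item 1 of Theorem \ref{theo:main} is sharp up to a constant factor. On the $d$-regular tree, $\tau\leq ed$ by Lemma \ref{lem:count}, while $\lambda_c\leq1/(d-2)$ \cite{Li99}.

The exponent $\kappa$ produced by our proof is large, and it cannot be smaller than $2$. Indeed, if $d$ leaves are attached to every vertex of $\Z$, then $\tau\geq d^{1-o(1)}$, while comparison with a branching random walk gives $\lambda_c\geq1/(2+\sqrt d)$. We expect this example to be essentially the worst one.

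\begin{conj}
Uniformly over all graphs, $\lambda_c\leq\tau(G)^{-1/2+o(1)}$ as $\tau(G)\to\infty$.
\end{conj}

For spatial models with heavy-tailed degrees, Theorem \ref{theo:main} turns the existence of a sub-critical phase into a counting problem. It would be interesting to use it to test the prediction of \cite{JLM1} that, in dimension $d$ and when long edges are rare, the relevant condition is a finite $d$-th moment of the degree.

\end{document}
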